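\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rem}{{\rm rem}}
\newcommand{\eop}{\hfill$\square$}

\title{Sharp sparsity barriers in smooth high-dimensional models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
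\maketitle

\begin{abstract}
We determine how well low-dimensional components of a sparse parameter can be
estimated in a general smooth model. Let $n$ be the sample size, $p$ the
dimension and $s$ the approximate sparsity. Suppose the model is well
conditioned and its densities have bounded partial derivatives up to order $r$.
We show that the worst-case minimax rate, simultaneously for all groups of $h$
parameters, is
$$\sqrt{h\log p/n}+(s\log p/n)^{r/(r+1)}.$$
No condition on the worst possible sub-direction is needed. We also find the
minimax rate for a single parameter. A new de-sparsified estimator is
asymptotically normal, with variance at most the Cram\'er--Rao bound, when
$s^{r/(r-1)}\log p=o(\sqrt n)$. Beyond this threshold there are models in which
no estimator is $\sqrt n$-consistent. Under the classical condition of three
bounded derivatives the barrier thus lies at $n^{1/3}$, up to logarithms,
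whereas for the linear model it lies at $n^{1/2}$. The sharp condition is
$s\log s\log p=o(\sqrt n)$ for analytic models and $s\log p=o(\sqrt n)$ for
exponential families. If the information is only bounded from below, it is
$s^2\log p=o(\sqrt n)$, however smooth the model.
\end{abstract}

\section{Introduction}

We study the estimation of a few components of a sparse parameter
$\theta^0\in\R^p$. In the linear model with unknown design distribution, a
single coefficient can be estimated at rate $1/\sqrt n$ when the sparsity $s$ is
at most of order $\sqrt n/\log p$, and in general not otherwise. For non-linear
models, the analysis of van de Geer \cite{vdG16} exhibits two further obstacles.
The first is the worst possible sub-direction, which is proportional to a column
of the inverse Fisher information. Its $\ell_1$-norm multiplies the error bounds.
The second is the remainder in the linearization of the model. It is bounded by
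the squared $\ell_1$-error, and for exponential families this leads in
\cite{vdG16} to the requirement $s=o(n^{1/4}/\log p)$.

One would like to know which of these obstacles belongs to the problem and which
to the method. We answer this question for general likelihood models. The first
obstacle can be removed. The second is real, and we find its exact size.

Our main result, Theorem \ref{main.thm}, gives minimax rates for groups of
parameters, in sup-norm, and for a single parameter, for $s$ up to $n/\log p$.
Upper and lower bounds agree up to constants. For inference on one parameter the
outcome is as follows. An asymptotically normal estimator with variance at most
the Cram\'er--Rao bound exists when
\begin{equation}\label{barrier.eq}
\kappa(s)\,s\log p=o(\sqrt n),
\end{equation}
with $\kappa(s)$ as in the table. If $\kappa(s)s\log p/\sqrt n\to\infty$ and
$p\ge s^3$, the class in question contains models that admit no
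$\sqrt n$-consistent estimator. We call the information \emph{stable} if the
information matrices at nearby points are comparable as quadratic forms. This is
true in particular if their eigenvalues are bounded from above and below.

\begin{center}
\begin{tabular}{lcc}
\hline
class of models & $\kappa(s)$ & barrier, up to logarithms\\
\hline
two or more derivatives, no stability & $s$ & $n^{1/4}$\\
$r$ derivatives, stable information & $s^{1/(r-1)}$ & $n^{(r-1)/(2r)}$\\
analytic, stable information & $\log s$ & $n^{1/2}$\\
exponential families, bounded statistics & $1$ & $n^{1/2}$\\
\hline
\end{tabular}
\end{center}

The lower bounds concern the least favourable model of a class; a particular
model may be easier. The likelihood, or in regression the likelihood given the
design, is correctly specified, and the estimators use an upper bound for $s$.

\subsection{Related work}

De-sparsifying goes back to \cite{ZZ14,vdGBRD14,JM14}. In the linear model,
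\cite{JM14} avoids sparsity of the worst possible sub-direction by means of a
convex program, which we adapt in Subsection \ref{clt.sec}. Necessity of the
$\sqrt n/\log p$ condition is shown in \cite{CG17} for the linear model and in
\cite{RSZZ15} for Gaussian graphical models. Efficiency bounds are studied in
\cite{JvdG18,vdG19}.

General theories for non-linear models are given in \cite{NL17,NNLL18,BCCHK18}.
They give sufficient conditions, which involve an exactly or approximately
sparse worst possible sub-direction and control of the remainder along it. For
generalized linear models with possibly non-differentiable loss, \cite{JvdG16}
requires $s^{3/2}\log p=o(\sqrt n)$, where $s$ also bounds the sparsity of this
direction. In \cite{XNL21} the conditions on the direction are dropped for
generalized linear models with $p^2=o(n)$. Higher order orthogonality
\cite{MSZ18,BJW26} is another way to reduce the remainder when suitable moment
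functions exist. We know of no earlier upper bound for general smooth sparse
models that is free of conditions on the sub-direction, nor of lower bounds
showing that their sparsity barrier depends on the number of derivatives.

Thresholds that depend on smoothness are familiar from the estimation of
functionals without sparsity \cite{INK86,Kol22,KL23,CK26}. With derivatives
measured in Euclidean operator norm, the typical rate there is
$n^{-1/2}+(p/n)^{r/2}$. We bound each partial derivative separately, as in the
classical conditions for maximum likelihood and their versions for growing
dimension \cite{FP04}, and obtain a rate of a different form. The critical
dimension in \cite{AS14} concerns a particular estimator, whereas our lower
bounds hold for all estimators.

Several of our tools are borrowed. Sampling from an $\ell_1$-ball is Maurey's
method \cite{Pis81}. Its bias is removed by extrapolation, as for Bernstein
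polynomials \cite{But53,JH20}. Adding side information to a posterior in rounds
is in the spirit of the pinning arguments of \cite{Mon08,RT12}, and Lemma
\ref{pure.lem} is a variant of the usual bound on cumulative Bayes prediction
error \cite{YB99}. The initial estimator is of Yatracos' type \cite{Yat85}.
Fitting a nuisance parameter to selected moments is related to calibrated
\cite{Tan20} and polyhedral \cite{JN20} estimation.

\subsection{Organization of the paper}

Section \ref{model.sec} contains the conditions and the minimax rates. Section
\ref{group.sec} gives the upper bound for groups of parameters. In Section
\ref{desp.sec} we construct the de-sparsified estimator and apply it to the four
classes in the table. The observations there need not be identically
distributed, so that fixed design regression is included. Section
\ref{lower.sec} presents the lower bounds. The proofs are collected in Section
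\ref{proofs.sec}. Most statements are for finite $n$, and we add asymptotic
scenarios to help in reading them.

\section{Smooth regular models}\label{model.sec}

Throughout, $n\ge2$, $p\ge\max(n,8)$, $K\ge1$ and
$$\lambda:=\sqrt{\log p/n}.$$
The letters $c,C,C_0,C_1$ denote positive constants that depend only on $K$ and
$r$, and so do the constants in $\asymp$.

Let $X_1,\dots,X_n$ be i.i.d.\ with density $f_{\theta^0}$ with respect to a
probability measure $Q$. The family $\{f_\theta:\theta\in\R^p\}$ is known. We
write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product
of $\cH:=L_2(Q)$, and $\dot f_\theta:\R^p\to\cH$ for the derivative. The
parameter lies in a compact convex set $\cC\subset\{\|\theta\|_2\le K\}$ that
contains $0$ and has non-empty interior. For $r\in\{2,3,\dots\}\cup\{\infty\}$,
let $\cM_r(K)$ be the class of models with the following properties.

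\begin{description}
\item[(B)] $f_\theta\le K$.
\item[(S$_r$)] The map $\theta\mapsto f_\theta\in\cH$ is $r$ times continuously
differentiable, and
$\|\partial_{j_1}\cdots\partial_{j_k}f_\theta\|\le K^kk!$ for all finite
$1\le k\le r$ and all $j_1,\dots,j_k$.
\item[(I$_+$)] $\|\dot f_\theta v\|\le K\|v\|_2$ for all $v\in\R^p$.
\item[(I$_-$)] $\|f_\theta-f_{\theta'}\|\ge\|\theta-\theta'\|_2/K$ for all
$\theta,\theta'\in\cC$.
\end{description}

We call a model with $r=\infty$ analytic. If also $f_\theta\ge1/K$, then
$\|\dot f_\theta v\|^2\asymp v^T\cI(\theta)v$, where $\cI(\theta)$ is the Fisher
information. Then (I$_+$) bounds its largest eigenvalue, and (I$_-$) is the
global form of a bound on its smallest eigenvalue. Nothing is assumed on the
sparsity or the $\ell_1$-norm of the columns of $\cI(\theta)^{-1}$.

As in \cite{ZZ14}, we measure approximate sparsity by the capped $\ell_1$-norm.
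For an integer $s$ put
$$\Theta(s):=\Bigl\{\theta\in\cC:\ \sum_{j=1}^p\min(|\theta_j|/\lambda,1)\le s\Bigr\}.$$
This set contains the $s$-sparse vectors in $\cC$. The risks of interest are
\begin{align*}
\cR_r^{\rm group}(h)&:=\sup_{\cM_r(K)}\ \inf_{\hat\theta}\ \sup_{\theta\in\Theta(s)}
 \E_\theta\max_{|J|\le h}\|\hat\theta_J-\theta_J\|_2,\\
\cR_r^{\rm single}&:=\sup_{\cM_r(K)}\ \inf_{\hat\theta_1}\ \sup_{\theta\in\Theta(s)}
 \E_\theta|\hat\theta_1-\theta_1|.
\end{align*}
The choice $h=1$ gives the risk in sup-norm.

\begin{theorem}\label{main.thm}
Let $K\ge7$, $2\le s\le\min(p^{1/3},\lambda^{-2})$ and $1\le h\le s$.

{\bf Part I} For $2\le r<\infty$,
$$\cR_r^{\rm group}(h)\asymp\sqrt h\,\lambda+(s\lambda^2)^{r/(r+1)}.$$
{\bf Part II} For $2\le r<\infty$,
$$\cR_r^{\rm single}\asymp n^{-1/2}+
\min\bigl\{s^{r/(r-1)}\lambda^2,\ (s\lambda^2)^{r/(r+1)}\bigr\}.$$
{\bf Part III} If $\lambda s\log s\le c$, then
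$\cR_\infty^{\rm single}\asymp n^{-1/2}+\lambda^2s\log s$.
\end{theorem}

\begin{remark}
The restriction $s\le p^{1/3}$ serves only the lower bounds. The upper bounds
use (B), (S$_r$) and (I$_+$) only within $\ell_1$-distance $\max(1,Cs\lambda)$ of
$\cC$. Parts I and II allow $s\lambda\to\infty$, so they do not rest on global
convergence in $\ell_1$.
\end{remark}

{\bf Standard asymptotic scenario I} Take $r=3$, as in the classical conditions,
and keep $K$ fixed. The rate in sup-norm is $\sqrt{\log p/n}+(s\log p/n)^{3/4}$.
It reduces to $\sqrt{\log p/n}$ if and only if $s=O((n/\log p)^{1/3})$. A single
parameter has rate $1/\sqrt n$ if and only if $s=O(n^{1/3}/(\log p)^{2/3})$.

\section{A bound for groups of parameters}\label{group.sec}

\subsection{An initial estimator}

The first step is standard. In convex problems the Lasso can play this role.

\begin{lemma}\label{pilot.lem}
Under (B), (I$_+$) and (I$_-$) there is an estimator $\tilde\theta$ with
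finitely many values, all in $\Theta(s)$, such that for every
$\theta^0\in\Theta(s)$ we have $\|\tilde\theta-\theta^0\|_1\le C_0s\lambda$ with
probability at least $1-1/p$.
\end{lemma}

We compute $\tilde\theta$ from separate data and from now on treat it as fixed.
Write $\BB(R):=\{\theta:\|\theta-\tilde\theta\|_1\le R\}$.

\subsection{A local bound}

The next theorem applies to arbitrary contrasts, sparse or not.

\begin{theorem}\label{local.thm}
Let $2\le r<\infty$, $\tilde\theta\in\cC$ and $R>0$. Assume (B), (S$_r$) and
(I$_+$) on $\BB(5R)$, and (I$_-$) on $\cC_R:=\cC\cap\BB(R)$. For every finite set
$\cA$ of Euclidean unit vectors there is an estimator $\hat\theta$ with values in
$\cC_R$ such that
$$\sup_{\theta\in\cC_R}\E_\theta\max_{a\in\cA}|a^T(\hat\theta-\theta)|
\le C\Bigl(\sqrt{\log|\cA|/n}+\lambda+(R\lambda)^{r/(r+1)}\Bigr).$$
\end{theorem}

The proof bounds the Bayes risk of every prior, so it is not constructive. It
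rests on two lemmas. The first says that a small amount of side information
hardly moves the posterior mean of the density. Let $X^i:=(X_1,\dots,X_i)$.

\begin{lemma}\label{pure.lem}
Let $\theta$ have a finitely supported prior and let (B) hold. Let $\xi$ be any
random variable with at most $N$ values. It may depend on both $\theta$ and
$X^n$. Then
$$\sum_{i=0}^{n-1}\E\bigl\|\E(f_\theta\mid X^i,\xi)-\E(f_\theta\mid X^i)\bigr\|^2
\le16K\log N.$$
\end{lemma}

We need the same conclusion for the posterior mean of $\theta$. The difficulty
is that $\E f_\theta$ differs from $f_{\E\theta}$. The second lemma linearizes
the model with the help of a few random vertices of the ball. For
$\theta\in\BB(R)$, let $V$ be equal to
$\tilde\theta+R\,{\rm sign}(\theta_j-\tilde\theta_j)e_j$ with probability
$|\theta_j-\tilde\theta_j|/R$, $j=1,\dots,p$, and to $\tilde\theta$ otherwise.
Then $V$ has mean $\theta$ and lies in a fixed set of $2p+1$ points. Let
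$V_1,V_2,\dots$ be independent copies of $V$.

\begin{lemma}\label{sample.lem}
Assume (S$_r$), $2\le r<\infty$, and (I$_+$) on $\BB(5R)$. For every integer
$k\ge1$ there is a linear map
$T=T(\bar\theta,V_1,\dots,V_{(2r+1)k}):\R^p\to\cH$, depending continuously on
$\bar\theta$, with $\|Tv\|\le C\|v\|_2$ and
$$\bigl\|f_\theta-f_{\bar\theta}-(\E_\theta T)(\theta-\bar\theta)\bigr\|
\le C(R/\sqrt k)^r,\qquad\forall\ \theta,\bar\theta\in\BB(R).$$
\end{lemma}

Revealing the vertices costs $\sqrt k\lambda$ by Lemma \ref{pure.lem}. Balancing
this with $(R/\sqrt k)^r$ explains the exponent $r/(r+1)$.

\section{De-sparsifying}\label{desp.sec}

In this section $X_1,\dots,X_n$ are independent, and $X_i$ has density
$f_{\theta^0,i}$ with respect to a probability measure $Q_i$. The space $\cH$
now consists of $n$-tuples of functions, with
$\langle g,g'\rangle:=n^{-1}\sum_i\int g_ig_i'\,dQ_i$. We put
$f_\theta:=(f_{\theta,i})_{i=1}^n$ and
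$$P_ng:=\frac1n\sum_{i=1}^ng_i(X_i),\qquad
P_\theta g:=\langle g,f_\theta\rangle,\qquad P:=P_{\theta^0}.$$
The map $\theta\mapsto f_\theta$ is continuously differentiable. We write
$G:=\dot f_{\tilde\theta}$, with adjoint $G^*$, and $R=s\lambda$, where $s\ge2$
need not be an integer. The operator $G$ may be singular.

\subsection{A condition on the remainder}

A \emph{word} is a non-empty sequence $\alpha=(j_1,\dots,j_k)$ of indices. Its
length is $|\alpha|:=k$, and $\delta^\alpha:=\delta_{j_1}\cdots\delta_{j_k}$ for
$\delta\in\R^p$. Thus $\sum_{|\alpha|=k}|\delta^\alpha|=\|\delta\|_1^k$.

{\bf Condition R($L$)} We have $L\ge1$ and $LR\le1/2$, and there are linear
operators $A_\alpha$ on $\cH$, with $\|A_\alpha\|\le L^{|\alpha|}$, such that
$$\Bigl\|\Bigl(\dot f_{\tilde\theta+\delta}-G-\sum_\alpha\delta^\alpha A_\alpha G\Bigr)v\Bigr\|
\le L\lambda\|v\|_1,\qquad\forall\ \|\delta\|_1\le R,\ v\in\R^p.$$

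This condition follows from smoothness. We say that the information is
\emph{stable} if
\begin{equation}\label{stable.eq}
\|\dot f_\theta v\|\le K\|Gv\|,\qquad\forall\ \theta\in\BB(1),\ v\in\R^p.
\end{equation}

\begin{lemma}\label{cond.lem}
In each of the following cases Condition R($L$) holds with $L=C\kappa(s)$,
provided that $LR\le1/2$.
\begin{enumerate}
\item[(a)] (S$_2$) holds on $\BB(1)$, and $\kappa(s)=s$.
\item[(b)] (S$_r$) holds on $\BB(1)$ with $r<\infty$, the information is stable,
and $\kappa(s)=s^{1/(r-1)}$.
\item[(c)] (S$_\infty$) holds on $\BB(1)$, the information is stable, and
$\kappa(s)=\log s$.
\item[(d)] $f_{\theta,i}\propto\exp[(\theta-\tilde\theta)^T\psi_i]$ with
$\max_{i,j}|\psi_{i,j}|\le K$, and $\kappa(s)=1$.
\end{enumerate}
\end{lemma}

In (d), $Q_i$ is the law of $X_i$ at $\tilde\theta$. This case covers all
exponential families with bounded sufficient statistics, among them logistic
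regression with any bounded fixed design.

\subsection{The estimator}

Fix $j$ and a non-zero $\varphi\in\cH$ with $G^*\varphi$ close to $e_j$. It will
serve as influence function. Its mean depends on the curvature of the model
through the functions $A_\alpha^*\varphi$, whose means depend on it through the
functions $A_{\alpha'}^*A_\alpha^*\varphi$, and so on. We fit the parameter to
this whole tree of functions before de-sparsifying.

Choose $\Lambda\ge2L$. For a possibly empty sequence of words
$w=(\alpha_1,\dots,\alpha_l)$ with total length $|w|$, define
$$g_w:=\Lambda^{-|w|}A_{\alpha_l}^*\cdots A_{\alpha_1}^*\varphi/\|\varphi\|,
\qquad\hat Pg_w:=P_n[g_w]_{2^{-|w|}/\lambda},$$
where $[g]_M:=\max(-M,\min(g,M))$. Let $D$ be the smallest integer with
$(L/\Lambda)^D\le1/n$. Start at $\theta^{(0)}:=\tilde\theta$ and solve the linear
programs
\begin{equation}\label{LP.eq}
\theta^{(l+1)}\in\arg\min_{\theta\in\BB(R)}\ \max_{|w|\le D}\
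\bigl|\hat Pg_w-\langle g_w,f_{\theta^{(l)}}+G(\theta-\theta^{(l)})\rangle\bigr|.
\end{equation}
Let $\hat\theta$ be the result after $\lceil\log_2n\rceil$ steps. The
de-sparsified estimator is
$$\hat b_j:=\hat\theta_j+(P_n-P_{\hat\theta})\varphi.$$

\begin{theorem}\label{desp.thm}
Assume Condition R($L$), $\Lambda R\le1/8$, $\theta^0\in\BB(R)$,
$f_{\theta^0}\le K$ and $\max_k\|Ge_k\|\le K$. The set
$$\cT:=\Bigl\{\max_{|w|\le D}|\hat Pg_w-Pg_w|\le5K\lambda\Bigr\}$$
has probability at least $1-4/p^2$. On $\cT$,
$$\bigl|\hat b_j-\theta_j^0-(P_n-P)\varphi\bigr|
\le2R\|G^*\varphi-e_j\|_\infty+43K\Lambda R\lambda\|\varphi\|.$$
\end{theorem}

\begin{remark}
The fixed point argument of \cite{vdG16} is run in sup-norm, which is why it
needs an $\ell_1$-bound on an inverse information matrix. The tree supplies a
seminorm in which Newton's iteration contracts without such a bound.
\end{remark}

\begin{remark}
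If $Ls\log p\le n^{1/2-2\varepsilon}$ one may take $\Lambda=Ln^\varepsilon$. Then
$D=\lceil1/\varepsilon\rceil$, and the programs \eqref{LP.eq} have
$p^{O(1/\varepsilon)}$ constraints. Setting them up requires integrals under the
model.
\end{remark}

\subsection{Asymptotic normality}\label{clt.sec}

Define
$$\sigma_0^2:=\inf\{P\varphi^2:\ \|\dot f_{\theta^0}^*\varphi-e_j\|_\infty\le K\lambda\}.$$
If the average Fisher information $\cI:=\cI(\theta^0)$ is invertible, the choice
$\varphi=\dot f_{\theta^0}\cI^{-1}e_j/f_{\theta^0}$ shows that $\sigma_0^2$ is at
most the Cram\'er--Rao bound $(\cI^{-1})_{j,j}$. The definition also makes sense
for a fixed design with $p>n$.

Following \cite{JM14}, we choose $\varphi$ to minimize
$P_{\tilde\theta}\varphi^2$ subject to
\begin{equation}\label{JM.eq}
\|G^*\varphi-e_j\|_\infty\le6K^4L\lambda,\qquad|\varphi|\le2/\lambda,\qquad
\int\varphi_if_{\tilde\theta,i}\,dQ_i=0\quad\forall\ i.
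\end{equation}
Let $\hat\sigma^2$ be the minimum, and take $\Lambda=2L$.

\begin{corollary}\label{clt.cor}
Let $n\to\infty$ with $K$ fixed. Assume Condition R($L$), $\theta^0\in\BB(R)$ and
$\sigma_0\le K$, and that $1/K\le f_\theta\le K$ and
$\max_k|\partial_kf_\theta|\le K$ for $\theta\in\BB(R)$. If
$Ls\log p=o(\sqrt n)$, then
$$\sqrt n(\hat b_j-\theta_j^0)/\hat\sigma\rightsquigarrow N(0,1),
\qquad\hat\sigma\le\sigma_0+o(1).$$
\end{corollary}

{\bf Standard asymptotic scenario II} Suppose an independent initial estimator
lies within $\ell_1$-distance $Cs\lambda$ of $\theta^0$ with probability tending
to one. Under the boundedness conditions of Corollary \ref{clt.cor} and in each
case of Lemma \ref{cond.lem}, we obtain asymptotically valid confidence
intervals as soon as \eqref{barrier.eq} holds. In the setting of Section
\ref{model.sec}, Lemma \ref{pilot.lem} can be applied to $n_0=o(n)$ of the
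observations. This multiplies $s$ by $\sqrt{n/n_0}$, which may grow arbitrarily
slowly, so no efficiency is lost. For exponential families, the exponent $1/4$
in \cite{vdG16} thus becomes $1/2$, and the condition on the sub-direction
disappears.

\section{Lower bounds}\label{lower.sec}

Let $Q$ be the uniform distribution of $(x,y)\in\{\pm1\}^p\times\{\pm1\}$. Our
main example is the binary regression model
\begin{equation}\label{sine.eq}
f_\theta(x,y):=1+\tfrac12\,y\sin(x^T\mu(\theta)),\qquad
\mu(\theta):=\theta+q(\theta)e_1.
\end{equation}
We form disjoint blocks of $d^2$ indices from $\{2,\dots,p\}$, let $u(\theta)$ be
the vector of the sums of $\theta$ over the blocks, and take
\begin{equation}\label{q.eq}
q(\theta):=\frac td\Bigl(1-\cos\frac{\|u(\theta)\|_2}{t}\Bigr).
\end{equation}
For suitable $t$ and $d$, each partial derivative of $q$ is bounded, while its
curvature along a whole block is large. At $\theta=0$ the Fisher information is
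a multiple of the identity.

For a given model write
$\cR:=\inf_{\hat\theta_1}\sup_{\theta\in\Theta(s)}\E_\theta|\hat\theta_1-\theta_1|$.

\begin{theorem}\label{lower.thm}
Let $s$ be an integer with $2\le s\le\min(p^{1/3},\lambda^{-2})$. In (a), (c) and
(d) let also $s\lambda\le1$.
\begin{enumerate}
\item[(a)] There is a model that satisfies (B) and (S$_\infty$) on
$\{\|\theta\|_1\le2\}$ and (I$_-$) on $\cC=\{\|\theta\|_1\le1/4\}$, with a
universal $K$, for which $\cR\ge c\min(s^2\lambda^2,\lambda)$.
\item[(b)] For $2\le r<\infty$ there is a model in $\cM_r(7)$ with
$\cR\ge c\min\{s^{r/(r-1)}\lambda^2,(s\lambda^2)^{r/(r+1)}\}$.
\item[(c)] There is a model in $\cM_\infty(7)$ with $\cR\ge c\lambda^2s\log s$.
\item[(d)] There is an exponential family with statistics bounded by one, with
the eigenvalues of $\cI(0)$ in $[1/4,1/2]$ and with
$\cC=\{\|\theta\|_1\le1/4\}$, for which $\cR\ge cs\lambda^2$.
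\item[(e)] There is a model in $\cM_\infty(7)$ with $\cR\ge c/\sqrt n$ whose
minimax risk for groups of size $h\le s$ is at least $c\sqrt h\lambda$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{exact.rem}
The exponents are not an effect of approximate sparsity. Bound (b) remains true
for vectors with at most $s$ non-zero entries if $\lambda^2$ is replaced by $1/n$.
\end{remark}

{\bf Standard asymptotic scenario III} Let $p\ge s^3$ and $\log p=o(n)$. Since
$\Theta(s)$ increases with $s$ and $\lambda\sqrt n\to\infty$, parts (a)--(d) give
models with $\sqrt n\,\cR\to\infty$ whenever
$\kappa(s)s\log p/\sqrt n\to\infty$. So \eqref{barrier.eq} is sharp in all four
cases, including the logarithms.

\section{Proofs}\label{proofs.sec}

We use one concentration inequality. If $f_{\theta^0}\le K$ and $\|g\|\le\sigma$,
then with probability at least $1-2e^{-x}$,
\begin{equation}\label{clip.eq}
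|P_n[g]_M-Pg|\le\frac{K\sigma^2}M+\sigma\sqrt{\frac{2Kx}n}+\frac{2Mx}{3n}.
\end{equation}
The first term bounds the bias, because $|g-[g]_M|\le g^2/M$. The other two come
from Bernstein's inequality.

\subsection{Proof for Section \ref{model.sec}: Smooth regular models}

We deduce the main theorem from the later results, whose proofs do not use it.

{\bf Proof of Theorem \ref{main.thm}.} The lower bounds follow from Theorem
\ref{lower.thm} (b), (c) and (e). To see this for Part I, put
$z:=s^{r/(r-1)}\lambda$ and note that
\begin{equation}\label{z.eq}
s^{r/(r-1)}\lambda^2=\lambda z,\qquad
(s\lambda^2)^{r/(r+1)}=\lambda z^{(r-1)/(r+1)}.
\end{equation}
For $z\le1$ the second expression is at most $\lambda$. For $z\ge1$ it is the
smaller of the two.

For the upper bounds, apply Lemma \ref{pilot.lem} to half of the sample. This
gives a radius $R\asymp s\lambda$. We use estimators with bounded loss, so the
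event $\theta^0\notin\BB(R)$ contributes at most $C/p$ to the risk.

For Part I, let $\cA$ be the union over $|J|=h$ of $1/2$-nets of the unit spheres
of $\R^J$. We may take $|\cA|\le(5p)^h$, and
$\max_{|J|\le h}\|v_J\|_2\le2\max_{a\in\cA}|a^Tv|$. Now apply Theorem
\ref{local.thm} to the other half of the sample.

If $z\ge c$, Part II follows from Part I and \eqref{z.eq}. For $z\le c$ with $c$
small, and for Part III, we use Theorem \ref{desp.thm}. By (I$_-$),
$\|\dot f_\theta v\|\ge\|v\|_2/K$ in the interior of $\cC$, and by continuity on
all of $\cC$. Hence \eqref{stable.eq} holds with constant $K^2$. Lemma
\ref{cond.lem} gives Condition R($L$) with $L\asymp\kappa(s)$, and $\Lambda=2L$
satisfies $\Lambda R\le1/8$. Take $\varphi:=G(G^*G)^{-1}e_1$. Then
$G^*\varphi=e_1$, $\|\varphi\|\le K$ and
$\E|(P_n-P)\varphi|\le K^{3/2}/\sqrt n$. The projection of $\hat b_1$ on $[-K,K]$
therefore has risk at most $C(n^{-1/2}+\kappa(s)s\lambda^2)$. \eop

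\subsection{Proofs for Section \ref{group.sec}: A bound for groups of parameters}

{\bf Proof of Lemma \ref{pilot.lem}.} A vector in $\Theta(s)$ has at most $s$
entries of modulus at least $\lambda$. Its other entries have $\ell_1$-norm at
most $s\lambda$ and $\ell_2$-norm at most $\sqrt s\lambda$. Let $\cN$ be a maximal
$4\sqrt s\lambda$-separated subset of $\Theta(s)$. Deleting the small entries
leaves $s$-sparse vectors that are $2\sqrt s\lambda$-separated. By a volume
comparison, $|\cN|\le p^s(1+K\sqrt n)^s\le p^{Cs}$.

Consider the functions $g=(f_a-f_b)/\|f_a-f_b\|$ with $a\ne b$ in $\cN$. Apply
\eqref{clip.eq} with $M=1/(\sqrt s\lambda)$ and $x=Cs\log p$. With probability at
least $1-1/p$, they all satisfy $|P_n[g]_M-Pg|\le C\sqrt s\lambda$. Let
$\tilde\theta$ minimize $\max_g|P_n[g]_M-\langle g,f_a\rangle|$ over $a\in\cN$.
At a point $b\in\cN$ within $4\sqrt s\lambda$ of $\theta^0$ this criterion is at
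most $C\sqrt s\lambda$, by (I$_+$). Hence
$\|f_{\tilde\theta}-f_b\|\le C\sqrt s\lambda$, and
$\|\tilde\theta-\theta^0\|_2\le C\sqrt s\lambda$ by (I$_-$). Finally,
$\|\tilde\theta-\theta^0\|_1\le\sqrt{2s}\|\tilde\theta-\theta^0\|_2+2s\lambda$. \eop

{\bf Proof of Lemma \ref{pure.lem}.} Let $\bar f_i:=\E(f_\theta\mid X^i)$. For
each value $z$ of $\xi$, put $g_i^z:=\E(f_\theta\mid X^i,\xi=z)-\bar f_i$, or zero
if $z$ has conditional probability zero. This function is determined by $X^i$,
and $|g_i^z|\le K$. Define $S^z:=\sum_i\|g_i^z\|^2$ and
$$M_1^z:=\sum_{i=0}^{n-1}\bigl(\langle g_i^z,f_\theta\rangle-g_i^z(X_{i+1})\bigr),
\qquad
M_2^z:=\sum_{i=0}^{n-1}\bigl(g_i^z(X_{i+1})-\langle g_i^z,\bar f_i\rangle\bigr).$$
For fixed $z$, the first sum is a martingale for the filtration
$\sigma(\theta,X^i)$ and the second for the filtration $\sigma(X^i)$. In both,
the increments are bounded by $2K$ and have conditional variance at most
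$K\|g_i^z\|^2$. Let $\gamma:=1/(4K)$. From $e^x\le1+x+x^2$ for $|x|\le1$ we get
$\E\exp[\gamma(M_l^z-S^z/4)]\le1$ for $l=1,2$. By Jensen's inequality,
$$\gamma\,\E(M_l^\xi-S^\xi/4)\le\log\E\sum_z\exp[\gamma(M_l^z-S^z/4)]\le\log N.$$
Conditioning on $(X^i,\xi)$ shows that
$\E(M_1^\xi+M_2^\xi)=\sum_i\E\langle g_i^\xi,f_\theta-\bar f_i\rangle=\E S^\xi$.
Adding the two inequalities gives $\gamma\E S^\xi/2\le2\log N$. \eop

{\bf Proof of Lemma \ref{sample.lem}.} For $\|x\|_1\le2$ put
$m(x):=f_{\bar\theta+2Rx}/(K^rr!(2R)^r)$. By (S$_r$),
$\|D^rm(x)[v_1,\dots,v_r]\|\le\prod_i\|v_i\|_1$. For $1\le q\le r$, let $\cD_q$ be
the set of functions $D^{r-q}m(\cdot)[v_1,\dots,v_{r-q}]$ with $\|v_i\|_1\le1$.
Their $q$-th derivatives are bounded by one in the same sense. In this proof the
constants in $O(\cdot)$ depend on $r$ only.

\emph{Step 1: Taylor's formula in the mean.} Let $Y_1,\dots,Y_k$ be i.i.d.\ in the
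unit $\ell_1$-ball, with mean $y$. Put $z_l:=(Y_l-y)/k$ and
$Z_i:=z_1+\dots+z_i$. Then $\|z_l\|_1\le2/k$ and $\|y+Z_i\|_1\le1$. For
$g\in\cD_q$ let
$$\rho_g(z):=g(y+z)-\sum_{j<q}D^jg(y)[z^{\otimes j}]/j!.$$
Although $\|Z_i\|_1$ need not be small, we claim that
\begin{equation}\label{taylor.eq}
\|\E\rho_g(Z_i)\|=O(k^{-q/2}),\qquad0\le i\le k.
\end{equation}
Let first $q=1$. Since $r\ge2$, we have $g=DH[v]$ with $H\in\cD_2$ and
$\|v\|_1\le1$. Put $t:=k^{-1/2}$ and $g_t:=(H(\cdot+tv)-H)/t$. On the unit ball,
$\|g-g_t\|\le t/2$ and the second derivative of $g_t$ is bounded by $2/t$. Add
the centered $z_l$ one at a time. Each changes the mean of $g_t$ by at most
$4/(tk^2)$. So $\|\E\rho_g(Z_i)\|\le t+4/(tk)=5k^{-1/2}$.

For $q\ge2$ we use induction. We have
$$\rho_g(Z_l)-\rho_g(Z_{l-1})
=\sum_{j=1}^{q-1}D^j\rho_g(Z_{l-1})[z_l^{\otimes j}]/j!+O(k^{-q}).$$
The term $j=1$ has mean zero. For $j\ge2$ and given $z_l$, we have
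$D^j\rho_g(\cdot)[z_l^{\otimes j}]=(2/k)^j\rho_{g'}$ with
$g':=D^jg[(kz_l/2)^{\otimes j}]\in\cD_{q-j}$. The mean of this term is therefore
$O(k^{-j-(q-j)/2})=O(k^{-1-q/2})$. Also $k^{-q}\le k^{-1-q/2}$. Summing over $l$
proves \eqref{taylor.eq}.

\emph{Step 2: expansion in $1/k$.} We write $\pi(1/k)$ for any $\cH$-valued
polynomial in $1/k$ of degree at most $2r$, without constant term, whose
coefficients do not depend on $k$. Group equal indices in $\E Z_k^{\otimes j}$,
$j\ge1$. This writes it as a combination of fixed tensors with weights
$k^{-j}k(k-1)\cdots(k-l+1)$, $1\le l\le j/2$. So it is a polynomial in $1/k$ of
degree less than $j$ without constant term. With $\bar Y_k:=y+Z_k$ it follows that
\begin{equation}\label{expand.eq}
\E g(\bar Y_k)=g(y)+\pi(1/k)+O(k^{-q/2}),
\end{equation}
where $\pi$ has degree less than $r$. This extends to the convex hull of $\cD_q$.

\emph{Step 3: an Euler scheme.} Let $U_l:=(V_l-\bar\theta)/(2R)$, which lies in
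the unit ball and has mean $\Delta:=(\theta-\bar\theta)/(2R)$. Put
$S_i:=(U_1+\dots+U_i)/k$. For $1\le j<r$, the function
$g_j(x):=\E D^jm(x)[U_1^{\otimes j}]$ is in the convex hull of $\cD_{r-j}$.
Expanding $m(S_{i+1})-m(S_i)$ and summing gives
\begin{equation}\label{euler.eq}
\E m(S_k)-m(0)=\sum_{j=1}^{r-1}\frac{k^{-j}}{j!}\sum_{i=0}^{k-1}\E g_j(S_i)+O(k^{1-r}).
\end{equation}
Multiply the $U_l$ by independent Bernoulli($\tau$) variables, and let
$\bar Y_k^\tau$ be the average of the first $k$ products. It has the law of $S_N$
with $N$ an independent binomial$(k,\tau)$ variable. Every binomial probability
has integral $1/(k+1)$ over $\tau$. Thus
$$\sum_{i=0}^{k-1}\E g_j(S_i)=(k+1)\int_0^1\E g_j(\bar Y_k^\tau)\,d\tau-\E g_j(S_k).$$
By \eqref{expand.eq}, each term $j\ge2$ in \eqref{euler.eq} equals
$\pi(1/k)+O(k^{1-j-(r-j)/2})$, and the last exponent is at most $-r/2$. Applying
\eqref{expand.eq} also to $\E m(S_k)$, we find
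$$\frac1k\sum_{i=0}^{k-1}\E\,Dm(S_i)[\Delta]=m(\Delta)-m(0)+\pi(1/k)+O(k^{-r/2}).$$
In terms of $T_k:=k^{-1}\sum_{i<k}\dot f_{\bar\theta+2RS_i}$, this reads
$$(\E_\theta T_k)(\theta-\bar\theta)
=f_\theta-f_{\bar\theta}+\pi(1/k)+O\bigl(K^r(R/\sqrt k)^r\bigr).$$

\emph{Step 4: extrapolation.} Solve the Vandermonde system
$\sum_{l=1}^{2r+1}c_l=1$ and $\sum_{l=1}^{2r+1}c_ll^{-j}=0$ for $1\le j\le2r$.
Put $T:=\sum_lc_lT_{lk}$. The polynomial cancels, and
$\|Tv\|\le K\sum_l|c_l|\,\|v\|_2$ by (I$_+$). \eop

{\bf Proof of Theorem \ref{local.thm}.} We may assume that $\cA=-\cA$. Put
$$k:=\lceil(R^r/\lambda)^{2/(r+1)}\rceil,\qquad
\varepsilon^2:=(R/\sqrt k)^{2r}+k\lambda^2+\log|\cA|/n.$$
Then $\varepsilon$ is at most a constant times the asserted bound. Fix a finitely
supported prior on $\cC_R$. Let $\iota$ be uniform on $\{0,\dots,n-1\}$ and
independent of everything else, and let $\cG:=\sigma(\iota,X^\iota)$.

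\emph{Step 1: side information hardly moves the posterior mean.} We claim that
every random variable $\zeta$ with values in $\cA$ satisfies
\begin{equation}\label{claim.eq}
\E\|\E(\theta\mid\cG,\zeta)-\E(\theta\mid\cG)\|_2^2\le C\varepsilon^2.
\end{equation}
Given $(\theta,X^n,\zeta)$, draw independent vertices $V_1,V_2,\dots$ with mean
$\theta$ as in Lemma \ref{sample.lem}. For $l\ge0$, let $\cG_l$ be generated by
$\cG$, $\zeta$ and the first $l(2r+1)k$ vertices. Write
$$\vartheta_l:=\E(\theta\mid\cG_l),\qquad F_l:=\E(f_\theta\mid\cG_l),\qquad
F:=\E(f_\theta\mid\cG),$$
and $\Phi_l:=\E\|\vartheta_l-\E(\theta\mid\cG)\|_2^2$. We have to bound $\Phi_0$.
By convexity $\vartheta_l\in\cC_R$, and by the martingale property
$\E\|\vartheta_{l+1}-\vartheta_l\|_2^2=\Phi_{l+1}-\Phi_l$. Lemma \ref{pure.lem}
with $N=|\cA|(2p+1)^{l(2r+1)k}$ gives
\begin{equation}\label{one.eq}
\E\|F_l-F\|^2\le C(l+1)\varepsilon^2.
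\end{equation}
Next apply Lemma \ref{sample.lem} given $(\theta,\cG_l)$, with
$\bar\theta=\vartheta_l$ and the next $(2r+1)k$ vertices. Up to an error of norm
at most $C\varepsilon$, the difference $F_l-f_{\vartheta_l}$ equals
$$\E\bigl(T(\theta-\vartheta_l)\mid\cG_l\bigr)
=\E\bigl(T(\vartheta_{l+1}-\vartheta_l)\mid\cG_l\bigr).$$
The equality holds because $T$ is $\cG_{l+1}$-measurable. Therefore
\begin{equation}\label{two.eq}
\E\|F_l-f_{\vartheta_l}\|^2\le C(\Phi_{l+1}-\Phi_l)+C\varepsilon^2.
\end{equation}
Let $\vartheta_l'$ be a conditionally independent copy of $\vartheta_l$ given
$\cG$. By (I$_-$), and since $F$ is $\cG$-measurable,
$$\Phi_l=\tfrac12\E\|\vartheta_l-\vartheta_l'\|_2^2
\le\tfrac12K^2\E\|f_{\vartheta_l}-f_{\vartheta_l'}\|^2
\le K^2\E\|f_{\vartheta_l}-F\|^2.$$
Together with \eqref{one.eq} and \eqref{two.eq}, this yields
$\Phi_l\le C_1(\Phi_{l+1}-\Phi_l)+C_1(l+1)\varepsilon^2$. In other words,
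$$\Phi_l\le\varrho\,\Phi_{l+1}+\varrho\,(l+1)\varepsilon^2,\qquad
\varrho:=C_1/(1+C_1)<1.$$
As $\Phi_l\le4R^2$ for all $l$, iteration gives
$\Phi_0\le\varepsilon^2\sum_{l\ge1}l\varrho^l$. This proves \eqref{claim.eq}.

\emph{Step 2: the Bayes risk.} Write $|v|_\cA:=\max_{a\in\cA}a^Tv$. Let $\theta'$
be a conditionally independent copy of $\theta$ given $X^n$, and let
$\zeta\in\cA$ maximize $a^T(\theta-\theta')$. The pairs $(\theta,X^n)$ and
$(\theta',X^n)$ have the same law. So \eqref{claim.eq} applies to both, and
$\E(\theta\mid\cG)=\E(\theta'\mid\cG)$. Hence
\begin{align*}
\E|\theta-\E(\theta\mid X^n)|_\cA&\le\E|\theta-\theta'|_\cA=\E\,\zeta^T(\theta-\theta')\\
&=\E\,\zeta^T\bigl(\E(\theta\mid\cG,\zeta)-\E(\theta'\mid\cG,\zeta)\bigr)\le C\varepsilon.
\end{align*}

\emph{Step 3: the minimax risk.} Take a finite $n^{-2}$-net of $\cC_R$ in
$\ell_2$. The loss is convex, and Step 2 bounds the Bayes risk of every prior on
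the net. By the minimax theorem for finite parameter sets, some estimator with
values in $\cC_R$ has risk at most $C\varepsilon$ on the net. By (I$_+$), moving
$\theta$ by $n^{-2}$ changes the law of $X^n$ by at most $K/n$ in total
variation. The loss is at most $2K$, so the risk on $\cC_R$ is at most
$C\varepsilon+C/n$. \eop

\subsection{Proofs for Section \ref{desp.sec}: De-sparsifying}

{\bf Proof of Lemma \ref{cond.lem}.} Write $\|\cdot\|_{1\to\cH}$ for the norm of
operators from $\ell_1$ to $\cH$.

(a) Take $A_\alpha=0$. By (S$_2$),
$\|\dot f_{\tilde\theta+\delta}-G\|_{1\to\cH}\le2K^2s\lambda$.

(b) and (c). Let (S$_r$) hold for a finite $r$, and let $0<t\le1$. Put
$L_0:=e^2Kr/t$ and $\eta:=rK^rt^{r-1}$, and suppose $L_0R\le1/2$. Let
$$\Pi(\delta)=G+\sum_{1\le|\alpha|\le r-2}\delta^\alpha\Pi_\alpha$$
be the Taylor polynomial of $\delta\mapsto\dot f_{\tilde\theta+\delta}$, with
symmetric coefficients. For $\|\delta\|_1\le t$,
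\begin{equation}\label{Pi.eq}
\|\dot f_{\tilde\theta+\delta}-\Pi(\delta)\|_{1\to\cH}\le\eta\,(\|\delta\|_1/t)^{r-1}.
\end{equation}
We recover $\Pi_\alpha$ from values of $\Pi$. By Bernstein's lemma, a polynomial
of degree at most $r$ that is bounded by one on $[-1,1]$ is bounded by
$(|z|+\sqrt{1+|z|^2})^r\le e^{r|z|}$ at complex $z$. Cauchy's estimate on
$|z|=1/r$ bounds its $k$-th coefficient by $er^k$. By the Hahn--Banach theorem,
this coefficient is the integral against a fixed signed measure on $[-1,1]$ of
total variation at most $er^k$. Applied to $z\mapsto\Pi(tzx)$ with
$\|x\|_1\le1$, the measure returns $t^k\Pi_k(x)$, where $\Pi_k$ is the part of
$\Pi$ of degree $k$. For $\alpha=(j_1,\dots,j_k)$ and independent random signs
$\epsilon_i$, polarization gives
\begin{equation}\label{polar.eq}
\Pi_\alpha=\frac{k^k}{k!}\,\E\Bigl[\epsilon_1\cdots\epsilon_k\,
\Pi_k\Bigl(\frac1k\sum_{i=1}^k\epsilon_ie_{j_i}\Bigr)\Bigr].
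\end{equation}
So $\Pi_\alpha=\int\Pi\,d\nu_\alpha$ for a signed measure $\nu_\alpha$ on
$\{\|\delta\|_1\le t\}$ of total variation at most $(e^2r/t)^k$.

Put $E_\alpha:=\int\dot f_{\tilde\theta+\delta}\,d\nu_\alpha(\delta)$. Stability
gives $\|E_\alpha v\|\le L_0^k\|Gv\|$. Hence $E_\alpha=A_\alpha G$ with
$\|A_\alpha\|\le L_0^k$, where $A_\alpha$ is zero on the orthogonal complement of
the range of $G$. For $|\alpha|>r-2$ put $A_\alpha:=0$. By \eqref{Pi.eq},
$\|E_\alpha-\Pi_\alpha\|_{1\to\cH}\le L_0^k\eta$. The error in Condition R is
therefore at most
$$\eta\sum_{k\ge1}(L_0R)^k+\eta(R/t)^{r-1}\le3L_0\,\eta s\,\lambda.$$
For (b) take $t:=s^{-1/(r-1)}$, so that $\eta s=rK^r$, and $L:=3rK^rL_0$. For (c)
take $t:=1/(4K)$ and $r:=\lceil\log_2s\rceil+1$. Then
$\eta=rK4^{1-r}\le K2^{1-r}\le K/s$, and $L:=3KL_0\le C\log s$ will do.

(d) We have $Gv=v^T\psi_i-\int v^T\psi_i\,dQ_i$ in component $i$. So
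$\dot f_{\tilde\theta+\delta}=A(\delta)G$, where
$$(A(\delta)g)_i:=f_{\tilde\theta+\delta,i}\Bigl(g_i-\int g_if_{\tilde\theta+\delta,i}\,dQ_i\Bigr).$$
For complex $\delta$ with $\|\delta\|_1\le1/(2K)$, we have
$|f_{\tilde\theta+\delta,i}|\le e^{1/2}/(2-e^{1/2})<5$. Thus $A(\delta)$ is
holomorphic there, with norm at most $30$. Cauchy's estimate and \eqref{polar.eq}
give $A(\delta)=A(0)+\sum_\alpha\delta^\alpha A_\alpha$ with
$\|A_\alpha\|\le30(2eK)^{|\alpha|}$. Since $A(0)G=G$, the condition holds with
$L=60eK$ and error zero. \eop

{\bf Proof of Theorem \ref{desp.thm}.} There are at most $p^{2k}$ sequences $w$
with $|w|=k$, and $\|g_w\|\le(L/\Lambda)^k\le2^{-k}$. Apply \eqref{clip.eq} with
$x=(3k+2)\log p$. The resulting bound is
$$2^{-k}\lambda\bigl(K+\sqrt{2K(3k+2)}+2(3k+2)/3\bigr)\le5K\lambda.$$
The exceptional probabilities add up to at most $\sum_{k\ge0}2p^{-k-2}\le4/p^2$.

Define on $\cH$ the seminorm $|g|_*:=\sup_w|\langle g_w,g\rangle|$, where $w$ runs
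over all sequences. Then $|g|_*\le\|g\|$. Since
$A_\alpha^*g_w=\Lambda^{|\alpha|}g_{(w,\alpha)}$, we also have
$|A_\alpha g|_*\le\Lambda^{|\alpha|}|g|_*$. For $\theta\in\BB(R)$ let
$$\rem(\theta):=f_\theta-f_{\theta^0}-G(\theta-\theta^0).$$
Integrate Condition R($L$) along the segment from $\theta^0$ to $\theta$. As
$\sum_{k\ge1}(\Lambda R)^k\le2\Lambda R$, we obtain
\begin{equation}\label{rem.eq}
|\rem(\theta)|_*\le2\Lambda R\,|G(\theta-\theta^0)|_*+2LR\lambda.
\end{equation}
Now work on $\cT$, and put $x_l:=|G(\theta^{(l)}-\theta^0)|_*$. At
$\theta=\theta^0$, the objective in \eqref{LP.eq} is at most
$5K\lambda+|\rem(\theta^{(l)})|_*$. The same is then true at $\theta^{(l+1)}$.
For $|w|\le D$ it follows that
$$|\langle g_w,G(\theta^{(l+1)}-\theta^0)\rangle|\le10K\lambda+2|\rem(\theta^{(l)})|_*.$$
For $|w|>D$ the left side is at most $2KR/n\le K\lambda$. Using \eqref{rem.eq} and
$2LR\le\Lambda R\le1/8$, we get $x_{l+1}\le x_l/2+41K\lambda/4$. Since
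$x_0\le KR\le K/8$, this gives $|G(\hat\theta-\theta^0)|_*\le21K\lambda$. By
\eqref{rem.eq}, $|\rem(\hat\theta)|_*\le43K\Lambda R\lambda$. Finally,
$$\hat b_j-\theta_j^0-(P_n-P)\varphi
=(e_j-G^*\varphi)^T(\hat\theta-\theta^0)-\langle\varphi,\rem(\hat\theta)\rangle.$$
Here $\|\hat\theta-\theta^0\|_1\le2R$, and the last term is at most
$\|\varphi\|\,|\rem(\hat\theta)|_*$ in modulus. \eop

{\bf Proof of Corollary \ref{clt.cor}.} We have $LR\to0$ and
$f_{\tilde\theta}/f_{\theta^0}=1+O(R)$ uniformly. Let $\varphi^0$ attain
$\sigma_0^2$, so that $\|\varphi^0\|^2\le K^3$. Put
$A:=\sum_\alpha(\theta^0-\tilde\theta)^\alpha A_\alpha$ and
$\varphi^1:=\varphi^0+A^*\varphi^0$. Then $\|A\|\le2LR\le1$, and by Condition
R($L$),
$$\|G^*\varphi^1-e_j\|_\infty\le K\lambda+K^{3/2}L\lambda.$$
Truncating $\varphi^1$ at $1/\lambda$ changes each entry of $G^*\varphi^1$ by at
most $K\lambda\|\varphi^1\|^2\le4K^4\lambda$. Centering each component under
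$\tilde\theta$ changes no entry, because
$\int\partial_kf_{\tilde\theta,i}\,dQ_i=0$. Neither operation increases the
second moment under $P_{\tilde\theta}$, and the result satisfies \eqref{JM.eq}.
So $\hat\sigma\le\sigma_0+O(LR)$.

For the minimizer $\varphi$ we have
$1-o(1)\le\langle\varphi,Ge_j\rangle\le K\|\varphi\|\le K^{3/2}\hat\sigma$. Thus
$\hat\sigma$ and $\|\varphi\|$ stay away from zero and infinity. The remainder in
Theorem \ref{desp.thm} is $O(Ls\lambda^2)=o(n^{-1/2})$. The variance of
$\sqrt n(P_n-P)\varphi$ is $\hat\sigma^2(1+O(R))$, and its independent summands
are bounded by $4/\sqrt{\log p}\to0$. The Lindeberg--Feller theorem completes the
proof. \eop

\subsection{Proofs for Section \ref{lower.sec}: Lower bounds}

{\bf Proof of Theorem \ref{lower.thm}.} Write
$\theta_{-1}:=(\theta_2,\dots,\theta_p)$. In all models below $f_0=1$.

\emph{Step 1: a prior that cannot be detected.} Let $B,d\ge1$ be integers with
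$Bd\le s$. From $\{2,\dots,p\}$ form $B$ disjoint groups, each consisting of
$M:=\lfloor(p-1)/(Bd^2)\rfloor$ blocks of size $d^2$. Then
$B/M\le4s^2/p\le4p^{-1/3}$. Choose one block in each group, uniformly and
independently. Give the entries in the chosen blocks the value $\lambda/(8d)$,
and the other entries of $\theta_{-1}$ the value zero. Then
$$\|\theta_{-1}\|_1=Bd\lambda/8,\qquad\|\theta_{-1}\|_2=\sqrt B\lambda/8\le1/8,\qquad
\|u(\theta)\|_2=\sqrt Bd\lambda/8.$$
Whatever the value of $\theta_1$, the capped $\ell_1$-norm is at most
$1+s/8\le s$. We shall choose $\theta_1$ such that any two draws satisfy
\begin{equation}\label{inner.eq}
\langle f_\theta,f_{\theta'}\rangle\le\exp(\theta_{-1}^T\theta'_{-1}).
\end{equation}
Two independent draws share a binomial$(B,1/M)$ number $N$ of blocks, and
$\theta_{-1}^T\theta_{-1}'=N\lambda^2/64$. Hence the $\chi^2$-divergence of the
mixture law of $X^n$ from $Q^n$ satisfies
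$$1+\chi^2=\E\langle f_\theta,f_{\theta'}\rangle^n\le\E p^{N/64}
\le\exp\bigl(4p^{-1/3}(p^{1/64}-1)\bigr)\le2.$$
The total variation distance is thus at most $1/2$. Suppose a seminorm equals
$\tau$ on the support of the prior. By the triangle inequality, the risk at $0$
and the Bayes risk in this seminorm add up to at least $\tau/2$. So the minimax
risk is at least $\tau/4$.

\emph{Step 2: the sine model.} Let $x$ have independent random signs as entries,
and let $\|\mu\|_2,\|\mu'\|_2\le1/2$. Put $\mu_z:=z\mu+(1-z)\mu'$. From
$\cos a\ge1-a^2/2$ and $\E(x^Tv)^4\le3\|v\|_2^4$ we get
\begin{align*}
\E\bigl[(\sin x^T\mu-\sin x^T\mu')\,x^T(\mu-\mu')\bigr]
&=\int_0^1\E\bigl[(x^T(\mu-\mu'))^2\cos x^T\mu_z\bigr]dz\\
&\ge\tfrac58\|\mu-\mu'\|_2^2.
\end{align*}
By Cauchy--Schwarz, the corresponding densities are at distance at least
$5\|\mu-\mu'\|_2/16$.

Suppose next that $\mu$ and $\mu'$ agree wherever both are non-zero. Then
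$x^T\mu=a+b$ and $x^T\mu'=a+b'$ with $a,b,b'$ independent and symmetric. The inner
product of the two densities is
\begin{equation}\label{sineinner.eq}
1+\tfrac14\,\E\sin^2a\ \E\cos b\ \E\cos b'\le1+\mu^T\mu'/4.
\end{equation}

\emph{Step 3: membership of $\cM_r(7)$.} Consider \eqref{sine.eq} with
$\cC:=\{\|\theta\|_2\le1/4\}$. Suppose that $q$ does not depend on $\theta_1$,
vanishes at $0$, is $1$-Lipschitz in $\ell_2$, and has partial derivatives of
order $k\le r$ bounded by $k!$. Then $\mu$ and its inverse are $2$-Lipschitz. So
(B) and (I$_+$) hold, and Step 2 gives (I$_-$), since $5/32>1/7$. The partial
derivatives of $x^T\mu(\theta)$ of order $k$ are bounded by $2\cdot k!$. By Fa\`a
di Bruno's formula, those of $\sin x^T\mu(\theta)$ are bounded by
$$\sum_{l=1}^k2^l\binom{k-1}{l-1}\frac{k!}{l!}\le2^kk!.$$
This is (S$_r$).

The function \eqref{q.eq} is $1$-Lipschitz because
$\|u(\theta)\|_2\le d\|\theta\|_2$. The function $\cos\|u\|_2$ is entire. Along a
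line with unit speed it has the form $\cos\sqrt{(z+a)^2+b^2}$, which is of
exponential type one and bounded by one for real $z$. By Bernstein's inequality
\cite{Boa54}, all derivatives of such a function are bounded by one. A symmetric
multilinear form on Euclidean space attains its norm on the diagonal
\cite{Ban38}. So all mixed partial derivatives of $\cos\|u\|_2$ are bounded by
one, and those of $q$ of order $k$ are bounded by $t^{1-k}/d$. The model is
therefore in $\cM_r(7)$ for
$$t:=d^{-1/(r-1)}\quad(r<\infty),\qquad t:=1/\max(1,\log d)\quad(r=\infty).$$
In the second case we used $(\log d)^{k-1}\le(k-1)!\,d$.

\emph{Step 4: parts (b) and (c).} For $1\le d\le s$ take $B:=\lfloor s/d\rfloor$
and $\theta_1:=-q(\theta)$. Then $|\theta_1|\le1/8$, so $\theta\in\cC$. Moreover
$\mu(\theta)=(0,\theta_{-1})$, and \eqref{sineinner.eq} gives \eqref{inner.eq}.
If $sd\lambda^2\le t^2$, then $\|u(\theta)\|_2\le t$ and
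$$|\theta_1|\ge\frac{\|u(\theta)\|_2^2}{3dt}\ge\frac{s\lambda^2}{384\,t}.$$
For (b) take $d:=\lfloor\min\{s,(s\lambda^2)^{-(r-1)/(r+1)}\}\rfloor$. Then
$sd\lambda^2\le t^2$ and
$1/t\ge\frac12\min\{s^{1/(r-1)},(s\lambda^2)^{-1/(r+1)}\}$. For (c) take
$d:=\lfloor\sqrt s\rfloor$. Then $sd\lambda^2/t^2\le sd^2\lambda^2\le1$ and
$1/t\ge c\log s$. Both claims now follow from Step 1.

\emph{Step 5: part (a).} Use the density in \eqref{sine.eq} with a longer vector
$x$ and
$$\mu(\theta):=\bigl(\theta_1+\|u\|_2^2,\ \theta_{-1},\ {\rm vec}(uu^T)\bigr),
\qquad u=u(\theta).$$
On $\cC$ we have $\|\mu\|_2\le1/2$. Since $\|{\rm vec}(uu^T)\|_2=\|u\|_2^2$, also
$\|\theta-\theta'\|_2\le2\|\mu(\theta)-\mu(\theta')\|_2$. So Step 2 gives (I$_-$).
The function $x^T\mu(\theta)$ is quadratic in $\theta$, with partial derivatives
bounded by $9$ on $\{\|\theta\|_1\le2\}$. Hence (S$_\infty$) follows as in Step 3.
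Take $B:=1$, $d:=\lfloor\min(s,\lambda^{-1/2})\rfloor$ and
$\theta_1:=-\|u\|_2^2=-d^2\lambda^2/64$. Then $\theta\in\cC$ and
$\|u\|_2^4\le\lambda^2/64$. So $\mu^T\mu'\le2\theta_{-1}^T\theta_{-1}'$, and
\eqref{sineinner.eq} gives \eqref{inner.eq}. Step 1 yields the claim.

\emph{Step 6: part (d).} Let $Q$ be uniform on $\{0,1\}\times\{\pm1\}^{p-1}$. Take
$\psi_1(x):=x_1$ and $\psi_j(x):=x_1x_j$ for $j\ge2$. Then
$\cI(0)={\rm diag}(1/4,1/2,\dots,1/2)$. With
$\theta_1:=-\sum_{j\ge2}\log\cosh\theta_j$ the density is
$$f_\theta(x)=1-x_1+x_1\prod_{j\ge2}(1+x_j\tanh\theta_j).$$
So $\langle f_\theta,f_{\theta'}\rangle
=\frac12+\frac12\prod_{j\ge2}(1+\tanh\theta_j\tanh\theta_j')$, which implies
\eqref{inner.eq}. With $d:=1$ and $B:=s$ we have $\theta\in\cC$ and
$|\theta_1|=s\log\cosh(\lambda/8)\ge cs\lambda^2$.

\emph{Step 7: part (e).} Take $q=0$ in Step 3. The prior with $d:=1$, $B:=h$ and
$\theta_1:=0$ has $\max_{|J|\le h}\|\theta_J\|_2=\sqrt h\lambda/8$, which gives the
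bound for groups. For $\cR$, compare $0$ with $e_1/\sqrt n$ scaled by $1/8$. By
\eqref{sineinner.eq}, again $1+\chi^2\le2$. \eop

{\bf Proof of Remark \ref{exact.rem}.} In Steps 1 and 4 replace $s$ by $s-1$ and
$\lambda$ by $n^{-1/2}$. Cut each block into $d$ cells of size $d$. In a chosen
block, select one index in each cell at random, give it the value
$1/(8\sqrt n)$, and leave the other entries zero. Then $\theta$ has at most
$Bd+1\le s$ non-zero entries, $\|\theta_{-1}\|_2\le1/8$, and the block sums are as
before. Moreover
$$1+\chi^2\le\Bigl(1+\frac1M\Bigl[\Bigl(1+\frac{e^{1/64}-1}d\Bigr)^d-1\Bigr]\Bigr)^B\le2.$$
The rest of Step 4 is unchanged. \eop

\end{document}
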